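# Average size of central values and of Tate–Shafarevich groups of elliptic curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** The first moment of $L(E,1)$ over all elliptic curves over $\mathbb Q$ of height at most $X$ is estimated without any unproved hypothesis. The average is shown to lie between two powers of $\log X$, which proves a conjecture of Park, Poonen, Voight and Wood. The same is proved for $L'(E,1)$ over the curves of root number $-1$. It follows that the analytic order of the Tate–Shafarevich group, multiplied by the regulator, has average $X^{1/12+o(1)}$ in analytic rank $0$ and in analytic rank $1$.

## 1. Description of the problem

The order of the Tate–Shafarevich group varies greatly from one elliptic curve to another. For a curve of rank $0$, the Birch and Swinnerton-Dyer formula suggests that it is about the twelfth root of the height, provided that $L(E,1)$ is neither very large nor very small. J. Park, B. Poonen, J. Voight and M. M. Wood ([PPVW], Conjecture 6.3.2) conjectured that
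$$\operatorname*{Average}_{\operatorname{ht}(E)\le X}L(E,1)=X^{o(1)}.\tag{1.1}$$
They used this to calibrate their model, which predicts that only finitely many curves have rank greater than $21$.

For the quadratic twists of a fixed curve, such averages are classical (see for instance H. Iwaniec [Iw]). For the family of all curves, we know of no earlier unconditional proof of either inequality in (1.1). The upper bound follows from the Lindelöf hypothesis. M. P. Young ([Y2]) treated the first moment under the generalized Riemann hypothesis and a further hypothesis on the distribution of root numbers. M. Bhargava and A. Shankar ([BS1]) proved that $L(E,1)\neq0$ for a positive proportion of curves, but their method does not give the size of these values.

We shall prove (1.1) with powers of $\log X$ in place of $X^{o(1)}$, together with its analogue for the derivative (Theorem 4.1).

We use an unbalanced approximate functional equation, as in [Y2], with sums of lengths about $X^{2/3}$ and $X^{1/3}$. A single estimate for sums of coefficients controls both the first sum and the square of the second, and this gives the upper bound. For the lower bound we must also remove the second sum, which carries the root number. We twist every curve by primes $d$ of size $(\log X)^8$. The root number itself remains unknown, but its variation with $d$ is explicit and produces cancellation. The twists raise the height only by a power of $\log X$. (Twisting by $-1$ was used by S. Wong [Wo] and in [BS2] to balance root numbers in subfamilies.)

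## 2. Preliminaries

For $(a,b)\in\mathbb Z^2$, put $\Delta:=4a^3+27b^2$ and $\operatorname{ht}(a,b):=\max(4|a|^3,27b^2)$. If $\Delta\ne0$, let $E=E_{a,b}$ be the curve $y^2=x^3+ax+b$, with conductor $N$, root number $\omega$ and $L$-function $L(E,s)=\sum a_nn^{-s}$. The pair is *minimal* if no prime satisfies both $p^4\mid a$ and $p^6\mid b$. Every elliptic curve over $\mathbb Q$ comes from a unique minimal pair, which defines its height. The set $\mathcal E(X)$ of curves of height at most $X$ has $\asymp X^{5/6}$ elements. Our two objects of study are
$$\mathcal M_0(X):=\sum_{E\in\mathcal E(X)}L(E,1),\qquad \mathcal M_1(X):=\sum_{E\in\mathcal E(X),\ \omega=-1}L'(E,1).$$

**Theorem 2.1 (J. Guo, B. H. Gross–D. Zagier).** *If $E$ is an elliptic curve over $\mathbb Q$ then $L(E,1)\ge0$. If moreover $\omega=-1$ then $L'(E,1)\ge0$.*

Given modularity, the first assertion is in [Gu]. The second follows from the first and from the formula for the height of a Heegner point ([GZ]), applied with a quadratic field for which the twisted central value is non-zero ([Wa]).

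Let $P\ge3$ be an absolute constant, to be chosen in Section 4. Implied constants may depend on $P$ and on $\varepsilon>0$, whose value may change from line to line. We write $e(x):=e^{2\pi ix}$, and $\tau$ is the divisor function.

**Definition 2.1.** For every $(a,b)\in\mathbb Z^2$, let $\lambda=\lambda_{a,b}$ be the multiplicative function supported on integers with no prime factor $p\le P$ and given for $p>P$ by
$$\lambda(p):=-\frac1{\sqrt p}\sum_{x\bmod p}\Big(\frac{x^3+ax+b}{p}\Big),\qquad \sum_{i\ge0}\lambda(p^i)T^i:=\big(1-\lambda(p)T+\mathbf 1_{p\nmid\Delta}T^2\big)^{-1}.$$

Then $|\lambda(n)|\le\tau(n)$, and $\lambda(p^i)$ depends only on $(a,b)$ modulo $p$. Suppose that $\Delta\ne0$. Let $S$ consist of the primes $p\le P$ and the primes with $p^4\mid a$ and $p^6\mid b$. The equation is minimal outside $S$, and the Euler factors of $\lambda$ at $S$ are trivial. Hence
$$\mathcal L(z):=\sum_{n\ge1}\frac{\lambda(n)}{n^{1/2+z}}=\Pi(z)L(E,1+z),\qquad \Pi(z):=\prod_{p\in S}\Big(1-\frac{a_p}{p^{1+z}}+\frac{\mathbf 1_{p\nmid N}}{p^{1+2z}}\Big).$$
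This function is entire and satisfies
$$\mathcal L(-z)=Y(z)\mathcal L(z),\qquad Y(z):=\omega\Big(\frac N{4\pi^2}\Big)^z\frac{\Gamma(1+z)}{\Gamma(1-z)}\frac{\Pi(-z)}{\Pi(z)}.\tag{2.1}$$

Each local factor of $\Pi$ is a product of at most two terms $1-\rho p^{-z}$, where $|\rho|\le p^{-1/2}$ and the $\rho$ are permuted by conjugation. So $\Pi(0)>0$ and $Y$ is holomorphic for $\Re z>-1/2$. For $\sigma=\Re z\ge0$ we have $|1-\bar\rho p^z|\le p^\sigma|1-\rho p^{-z}|$. Moreover
$$m:=16|\Delta|/N$$
is an integer, divisible by $p^{12}$ for each $p\in S$ with $p>P$. Thus $N\prod_{p\in S}p^2\ll|\Delta|$, and Stirling's formula gives
$$Y(z)\ll|\Delta|^\sigma(1+|z|)^{2\sigma}\tag{2.2}$$
uniformly for bounded $\sigma\ge0$.

**Definition 2.2.** Put $\Lambda_0:=\mathcal L(0)$ and $\Lambda_1:=\mathbf 1_{\omega=-1}\mathcal L'(0)$. When $\Delta=0$, we take $\mathcal L$, $Y$, $\Lambda_0$ and $\Lambda_1$ to be zero.

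For $\Delta\neq0$ we have $\Lambda_0=\Pi(0)L(E,1)\ge0$ and $\Lambda_1=\mathbf 1_{\omega=-1}\Pi(0)L'(E,1)\ge0$. Differentiating (2.1) gives, for either sign,
$$\Lambda_1=\mathcal L'(0)+\tfrac12\kappa\Lambda_0,\qquad \kappa:=\frac{Y'(0)}{Y(0)}=\log N+O\big(\sqrt{\log(3|\Delta|)}\big).\tag{2.3}$$
The error term bounds $1+\sum_{p\mid\Delta}p^{-1/2}\log p$.

From now on $X$ is large, $\ell:=\log X$, $A:=X^{1/3}$ and $B:=X^{1/2}$. Fix a smooth function $w\ge0$ of integral $1$, supported in $[-2,2]$ and positive on $[-1,1]$. For a function $F$ on $\mathbb Z^2$, write
$$\langle F\rangle:=\frac1{AB}\sum_{a,b}w\Big(\frac aA\Big)w\Big(\frac bB\Big)F(a,b).$$

We shall need to know that the conductor is rarely much smaller than the discriminant.

**Lemma 2.2.** *If $M\ge1$ then $\langle\mathbf 1_{\Delta\ne0,\ m>M}\rangle\ll M^{-1/5}+X^{-1/20}$.*

**Proof of Lemma 2.2.** A prime $p\ge5$ dividing $\Delta$ exactly once divides $N$. So $m$ divides $96$ times the squarefull part of $\Delta$. If $m>M$, it follows that $q^2\mid\Delta$ for some $q>q_0:=(M/96)^{1/3}$.

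The pairs with $a=0$ contribute $O(1/A)$. For $a\ne0$, the congruence $27b^2\equiv-4a^3\pmod{q^2}$ has $\ll q^\varepsilon(q^2,a^3)^{1/2}$ solutions. The condition $c\mid a^3$ makes $a$ a multiple of a fixed integer which is at least $c^{1/3}$. Hence
$$\sum_{0<|a|\le2A}(q^2,a^3)^{1/2}\ll A\sum_{c\mid q^2}c^{1/6}\ll Aq^{1/3+\varepsilon}.$$
The range $q\le X^{1/3}$ therefore contributes
$$\ll\sum_{q_0<q\le X^{1/3}}\Big(\frac1{q^2}+\frac1B\Big)q^{1/3+\varepsilon}\ll M^{-2/9+\varepsilon}+X^{-1/18+\varepsilon}.$$

If $q>X^{1/3}$ then $\Delta=jq^2$ with $0<|j|\ll X^{1/3}$. For fixed $j$ and $a\neq0$, the equation $27b^2-jq^2=-4a^3$ has $O(X^\varepsilon)$ solutions with $|b|,q\ll X^{1/2}$, by the classical bound for binary quadratic equations ([VW], Lemma 3.5). This range contributes $O(X^{1/3+\varepsilon}/B)$. ∎

## 3. The coefficients on average

### 3.1. Setting up

We begin with an inequality for the exponential sums that Poisson summation will produce. A bar over an integer denotes its inverse modulo the denominator.

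**Lemma 3.1.** *Let $1\le t,H,J\le X$ with $t$ an integer, and let $|x_{h,k}|\le1$. For $r\ge1$ put*
$$F_k(r):=\mathbf 1_{(r,2tk)=1}\Big(\frac kr\Big)\sum_{|h|\le H}x_{h,k}\,e\Big(\frac{h^3\bar r}{tk^2}\Big).$$
*If $I\subset(0,\infty)$ is an interval of length $|I|$ then*
$$\sum_{r\in I}\Big|\sum_{J\le|k|<2J}F_k(r)\Big|^2\ll X^\varepsilon\big(|I|+tJ^4\big)\Big(JH+\frac{H^2}{(t^2J)^{1/3}}\Big).$$

**Proof of Lemma 3.1.** Write $\|F\|^2$ for the mean of $|F|^2$ over a period. The function $F_k$ has period $4tk^2$. So $\sum_kF_k$ is a trigonometric polynomial whose distinct frequencies are at least $(64tJ^4)^{-1}$ apart modulo $1$. The dual form of the large sieve ([IK], Theorem 7.7) and Parseval's identity bound our sum by $O\big((|I|+tJ^4)\|\sum_kF_k\|^2\big)$.

**The norm of $F_k$.** Put $q:=tk^2$. Extending the mean over $\bar r$ to all classes modulo $q$ gives
$$\|F_k\|^2\le\#\{|h|,|h'|\le H:\ h^3\equiv h'^3\bmod q\}.$$
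Consider the non-zero pairs with greatest common divisor $\delta$, and put $q_\delta:=q/(q,\delta^3)$. Then $h/\delta\equiv\zeta h'/\delta\pmod{q_\delta}$ for one of the $O(q^\varepsilon)$ cube roots of unity $\zeta$. Each such congruence defines a lattice of determinant $q_\delta$. It contains $O(1+H^2/(\delta^2q_\delta))$ vectors with coprime coordinates of size at most $H/\delta$. Since
$$\sum_{\delta\ge1}\frac{(q,\delta^3)}{\delta^2}\le\sum_{c\mid q}c\sum_{\delta:\ c\mid\delta^3}\frac1{\delta^2}\ll q^{1/3+\varepsilon},$$
we obtain
$$\|F_k\|^2\ll X^\varepsilon\big(H+H^2(tJ^2)^{-2/3}\big).\tag{3.1}$$

**Orthogonality.** Write $k=k_1k_2$, where $k_1$ is the product of the primes $p\nmid2t$ dividing $k$ exactly once. We claim that $F_k$ and $F_{k'}$ are orthogonal if $k_2=k_2'$ and $k_1\ne k_1'$.

After exchanging $k$ and $k'$ if necessary, there is a prime $p\mid k_1$ with $p\nmid2tk'$. By quadratic reciprocity and the Chinese remainder theorem, the mean of each term of $F_k\overline{F_{k'}}$ contains a factor
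$$\sum_{y\bmod p^2}\Big(\frac yp\Big)e\Big(\frac{ch^3y}{p^2}\Big),\qquad p\nmid c.$$
If $p\nmid h$, the shift $y\mapsto y+p$ shows that this is zero. If $p\mid h$, the exponential is trivial and the sum is again zero. This proves the claim.

Consequently
$$\Big\|\sum_kF_k\Big\|\le\sum_{|k_2|<2J}\Big(\frac{2J}{|k_2|}\Big)^{1/2}\max_k\|F_k\|\ll X^\varepsilon J^{1/2}\max_k\|F_k\|,$$
because $|k_2|$ is a squarefull number times a divisor of $2t$. We conclude by (3.1). ∎

### 3.2. Squarefree indices

Put $Q:=X^{17/25}$. What matters is that $17/25>2/3$.

**Theorem 3.2.** *If $g:\mathbb Z^2\to\mathbb C$ has period $t$ in each variable and $|g|\le1$ then*
$$\sum_{\substack{1<r\le Q/t^2\\ (r,t)=1}}\frac{\mu^2(r)}{\sqrt r}\,\big|\langle g\,\lambda(r)\rangle\big|\ll X^{-1/400},$$
*uniformly in $t$ and $g$.*

**Remark 3.1.** The related sums over primes were treated up to the exponent $5/9$ by A. Brumer ([Br]) and $2/3$ by D. R. Heath-Brown ([HB]). M. P. Young ([Y1]) reached $7/9$ under the generalized Riemann hypothesis, and S. Baier and L. Zhao ([BZ]) reached $7/10$ unconditionally. The complete sum below, the use of reciprocity and the use of Weyl's inequality for small $k$ come from these works. We need composite indices, absolute values and uniformity in $g$, which Lemma 3.1 provides.

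**Proof of Theorem 3.2.** We may suppose that $r$ is squarefree with all prime factors greater than $P$. Then
$$\sum_{\alpha,\beta\bmod r}\lambda_{\alpha,\beta}(r)\,e\Big(\frac{h\alpha+k\beta}r\Big)=\eta_r\,r\Big(\frac kr\Big)e\Big(-\frac{h^3\bar k^2}r\Big),$$
where $|\eta_r|=1$, $\eta_r$ depends only on $r$, and the right side is zero if $(k,r)>1$. Indeed, after inserting the definition of $\lambda$, the sum over $\beta$ is a Gauss sum and the sum over $\alpha$ forces $kx\equiv h$.

Poisson summation modulo $tr$ now gives
$$|\langle g\lambda(r)\rangle|\le\frac1{rt^2}\sum_{u,v\bmod t}|G_{u,v}(r)|,$$
where
$$G_{u,v}(r):=\sum_h\sum_{(k,r)=1}\hat w\Big(\frac{hA}{tr}\Big)\hat w\Big(\frac{kB}{tr}\Big)e\Big(\frac{hu+kv}t\Big)\Big(\frac kr\Big)e\Big(-\frac{h^3\overline{tk^2}}r\Big).$$
Since $r>1$, the value $k=0$ does not occur.

Fix $u,v$ and restrict to $R<r\le2R$, where $R\ge1$ and $t^2R\le Q$. Put
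$$H:=X^\varepsilon tR/A,\qquad K:=X^\varepsilon tR/B.$$
Up to an error $O(X^{-10})$, we may restrict to $|h|\le H$ and to dyadic ranges $J\le|k|<2J$ with $1\le J\le K$. In particular we may suppose that $H\ge1$. Let $G(r)$ be one of these pieces. By the Cauchy–Schwarz inequality, it suffices to prove
$$\Sigma:=\frac1{R^2}\sum_{\substack{R<r\le2R\\(r,2t)=1}}|G(r)|^2\ll X^{-1/150+\varepsilon}.\tag{3.2}$$

**Estimation of $\Sigma$ when $t^2J\le X^{1/15}$.** The phase is a cubic polynomial in $h$ whose leading coefficient has exact denominator $r$, and $\hat w$ has bounded variation. By Weyl's inequality ([Va], Lemma 2.4), the sum over $h$ is
$$\ll X^\varepsilon\big(H^{3/4}+HR^{-1/4}+(HR)^{1/4}\big).$$
Summing trivially over $k$ and using $t^2R\le Q$, we get
$$\Sigma\ll X^\varepsilon J^2\Big(\frac{H^{3/2}}R+\frac{H^2}{R^{3/2}}+\frac{H^{1/2}}{R^{1/2}}\Big)\ll tJ^2X^{-4/25+\varepsilon}\ll X^{-2/75+\varepsilon}.$$

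**Estimation of $\Sigma$ when $t^2J>X^{1/15}$.** We use the reciprocity relation
$$-\frac{\overline{tk^2}}r\equiv\frac{\bar r}{tk^2}-\frac1{tk^2r}\pmod1.$$
It gives $G(r)=\Phi(r,r)$, where $\Phi(r,y)$ is the sum $\sum_kF_k(r)$ of Lemma 3.1 with coefficients
$$x_{h,k}(y):=\hat w\Big(\frac{hA}{ty}\Big)\hat w\Big(\frac{kB}{ty}\Big)e\Big(\frac{hu+kv}t-\frac{h^3}{tk^2y}\Big).$$
For $R\le y\le2R$ we have $x'_{h,k}(y)\ll Z/R$, where $Z:=H^3/(tJ^2R)=X^\varepsilon K^2/J^2\ge1$.

Cut $(R,2R]$ into $\lceil Z\rceil$ equal intervals. If $r$ lies in such an interval $I$, with left endpoint $y_0$, then
$$|\Phi(r,r)|^2\le2|\Phi(r,y_0)|^2+2|I|\int_I|\partial_y\Phi(r,y)|^2\,dy.$$
Apply Lemma 3.1 for each fixed $y$ and add over the intervals. This gives
$$\begin{aligned}\Sigma&\ll\frac{X^\varepsilon}{R^2}\big(R+tK^2J^2\big)\Big(JH+\frac{H^2}{(t^2J)^{1/3}}\Big)\\
&\ll X^\varepsilon\Big(\frac{KH}R+\frac{H^2}{RX^{1/45}}+\frac{tK^5H}{R^2}+\frac{t^{1/3}K^{11/3}H^2}{R^2}\Big)\\
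&\ll X^\varepsilon\Big(\frac Q{X^{5/6}}+\frac Q{X^{2/3+1/45}}+\frac{Q^4}{X^{17/6}}+\frac{Q^{11/3}}{X^{5/2}}\Big).\end{aligned}$$
The four exponents of $X$ are $-23/150$, $-2/225$, $-17/150$ and $-1/150$. This proves (3.2). ∎

### 3.3. Two Dirichlet polynomials

Put $U:=X^{2/3}$, $W:=X^{67/100}$, $D:=\ell^8$ and
$$\mathcal D:=\{d\text{ prime}:\ D<d\le2D,\ d\equiv1\bmod4\},$$
so that $\#\mathcal D\asymp D/\log D$. Let $\chi_d$ be the Legendre symbol modulo $d$, and let $\chi_1:=1$. The function
$$V(y):=\frac1{2\pi i}\int_{(2)}y^{-s}e^{s^2}\frac{ds}s=\frac1{2\sqrt\pi}\int_{\log y}^\infty e^{-v^2/4}\,dv$$
decreases from $1$ to $0$. For $d\in\mathcal D\cup\{1\}$, define
$$\mathcal A_d(\alpha):=\sum_{n\le W}\frac{\chi_d(n)\lambda(n)}{n^{1/2+\alpha}}V\Big(\frac nU\Big),\qquad \mathcal B_d(z):=\sum_{n\le\sqrt W}\frac{\chi_d(n)\lambda(n)}{n^{1/2+z}}.$$

**Theorem 3.3.** *Uniformly for $|\alpha|\le1/\ell$, $\Re z\ge0$ and $d\in\mathcal D\cup\{1\}$, we have*
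$$|\langle\mathcal A_d(\alpha)\rangle-1|\le C_0P^{-1/2}+o(1),\tag{3.3}$$
$$\langle|\mathcal B_d(z)|^2\rangle\ll\ell,\tag{3.4}$$
*where $C_0$ does not depend on $P$. If $d,d'\in\mathcal D$ are distinct then*
$$\langle\mathbf 1_{d\mid\Delta}|\mathcal B_d(z)|^2\rangle\ll\ell/D,\tag{3.5}$$
$$\big\langle\chi_d(\Delta)\chi_{d'}(\Delta)\mathcal B_d(z)\overline{\mathcal B_{d'}(z)}\big\rangle\ll\ell/D.\tag{3.6}$$

**Proof of Theorem 3.3.** For fixed $a$ and $p>P$, let $\mathbb E_p$ denote the mean over $b$ modulo $p$. Clearly $\mathbb E_p\lambda(p)=0$. The sum $\sum_{b\bmod p}\big(\frac{(b+u)(b+v)}p\big)$ equals $p-1$ if $u\equiv v$ and $-1$ otherwise. Therefore
$$\mathbb E_p\big(\lambda(p)^2\big)=\frac1p\#\{(x,y)\in\mathbb F_p^2:\ (x-y)(x^2+xy+y^2+a)=0\}-1.$$
If $p\nmid a$, the number of points is $2p+O(1)$. Since $\lambda(p^2)=\lambda(p)^2-\mathbf 1_{p\nmid\Delta}$ and $\Delta$ is then a separable quadratic polynomial in $b$, we have
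$$\mathbb E_p\big(\lambda(p)^2\big)=1+O\Big(\frac1p\Big),\qquad\mathbb E_p\lambda(p^2)\ll\frac1p,\qquad\mathbb E_p\Big(\frac\Delta p\Big)\ll\frac1p\qquad(p\nmid a).\tag{3.7}$$

We treat (3.4), (3.5) and (3.6) together. Take respectively $c=1$, $d$, $dd'$ and $\varphi=1$, $\mathbf 1_{d\mid\Delta}$, $\chi_d(\Delta)\chi_{d'}(\Delta)$. Write $\varphi=\prod_p\varphi_p$ in the obvious way, with $\varphi_p=1$ for $p\nmid c$. It suffices to bound
$$\sum_{n,n'\le\sqrt W}\frac{|\langle\varphi\lambda(n)\lambda(n')\rangle|}{\sqrt{nn'}}.$$
Let $r$ be the product of the primes $p\nmid c$ dividing $nn'$ exactly once. Let $n_0,n_0'$ be the parts of $n,n'$ prime to $r$, and put $f:=n_0n_0'$. Then $\varphi\lambda(n)\lambda(n')=g\lambda(r)$, where $g:=\varphi\lambda(n_0)\lambda(n_0')\ll X^\varepsilon$. This function has period $t:=\prod_{p\mid cf}p$, which is prime to $r$, and
$$t^2r\le c^2fr\le c^2W\le Q.$$

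**Estimation of the terms with $r>1$.** For fixed $n_0,n_0'$, each $r$ occurs at most $\tau(r)$ times. The integer $f$ is a squarefull number times a divisor of $c$, so $\sum_{f\le W}\tau(f)f^{-1/2}\ll X^\varepsilon$. By Theorem 3.2 these terms contribute $O(X^{-1/400+\varepsilon})$.

**Contribution of the terms with $r=1$.** Here $t\le\sqrt Q=BX^{-4/25}$. Poisson summation therefore replaces the average over $b$ by the mean modulo $t$, with an error $O(X^{-10})$. This mean factors over the primes dividing $t$. The contribution is thus
$$\ll X^{-1}+\frac1A\sum_{|a|\le2A}\prod_{p\le X}\sigma_p(a),\qquad\sigma_p(a):=\sum_{i,i'\ge0}\frac{\big|\mathbb E_p\big(\varphi_p\lambda(p^i)\lambda(p^{i'})\big)\big|}{p^{(i+i')/2}},$$
with $\sigma_p=1$ for $p\le P$.

For $p\nmid c$, (3.7) gives $\sigma_p(a)\le1+1/p+O(p^{-3/2}+\mathbf 1_{p\mid a}/p)$. The product over these primes is $\ll\ell\,\theta(a)$, where
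$$\theta(a):=\prod_{p\mid a,\ P<p\le X}\Big(1+\frac Cp\Big)$$
and $C$ is absolute.

In case (3.5) we have $\sigma_d(a)\ll1/D$, since at most two classes $b$ satisfy $d\mid\Delta$. In case (3.6), (3.7) gives $\sigma_p(a)\ll D^{-1/2}+\mathbf 1_{p\mid a}$ for $p=d,d'$. Finally, expanding $\theta$ shows that
$$\frac1A\sum_{|a|\le2A,\ c'\mid a}\theta(a)\ll\frac1{c'}\qquad(c'\mid c),$$
the term $a=0$ being $O(\ell^C/A)$. The three estimates follow.

**The mean of $\mathcal A_d$.** We have $|n^{-\alpha}V(n/U)|\le3$ for $n\le W$. The term $n=1$ gives $1+o(1)$. Apply the preceding decomposition to the other terms, with $c=n'=1$. Those with $r>1$ give $o(1)$. By (3.7), those with $r=1$ are bounded by an absolute constant times
$$\frac1A\sum_{|a|\le2A}\Big(\theta(a)\prod_{p>P}\big(1+Cp^{-3/2}\big)-1\Big)+o(1).$$
The product is $1+O(P^{-1/2})$. The mean of $\theta(a)-1$ over $a\ne0$ is $\ll\prod_{p>P}(1+Cp^{-2})-1\ll1/P$. These constants do not depend on $P$, which proves (3.3). ∎

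## 4. Estimation of the first moments

**Theorem 4.1.** *If $j\in\{0,1\}$ and $X$ is large enough then*
$$(\log X)^{j-38}\ll\frac{\mathcal M_j(X)}{\#\mathcal E(X)}\ll(\log X)^{j+\frac12}\log\log X.$$
*In particular, (1.1) holds.*

**Proof of Theorem 4.1.** For $d\in\mathcal D\cup\{1\}$, let $\mathcal L_d$, $Y_d$ and $N_d$ be the objects attached to the pair $(d^2a,d^3b)$. This pair defines the twist of $E_{a,b}$ by $\chi_d$, and $\lambda_{d^2a,d^3b}(n)=\chi_d(n)\lambda_{a,b}(n)$ for all $n$.

Suppose that $|a|\le2A$, $|b|\le2B$, $\Delta\ne0$ and $|\alpha|\le1/\ell$. In
$$\frac1{2\pi i}\int_{(2)}\mathcal L_d(\alpha+s)U^se^{s^2}\frac{ds}s,$$
move the contour to $\Re s=-2$, change $s$ into $-s$ and use (2.1). We find
$$\mathcal L_d(\alpha)=\sum_{n\ge1}\frac{\chi_d(n)\lambda(n)}{n^{1/2+\alpha}}V\Big(\frac nU\Big)+\frac1{2\pi i}\int_{(2)}Y_d(s-\alpha)\mathcal L_d(s-\alpha)U^{-s}e^{s^2}\frac{ds}s.$$

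The terms $n>W$ of the first sum are negligible. In the integral, expand $\mathcal L_d$ as a Dirichlet series. For the terms $n>\sqrt W$, move the contour far to the right. They are negligible by (2.2), since $d^6X/(U\sqrt W)\ll\ell^{48}X^{-1/600}$. For the other terms, move it to $\Re s=2/\ell$. Thus
$$\mathcal L_d(\alpha)=\mathcal A_d(\alpha)+\frac1{2\pi i}\int_{(2/\ell)}Y_d(s-\alpha)\mathcal B_d(s-\alpha)U^{-s}e^{s^2}\frac{ds}s+O(X^{-1}).\tag{4.1}$$
On this line $z=s-\alpha$ satisfies $0\le\Re z\le3/\ell$. We have
$$Y_d(z)\ll1+|z|,\qquad\int_{(2/\ell)}(1+|s|)\,|e^{s^2}|\,\frac{|ds|}{|s|}\ll\log\ell.\tag{4.2}$$

There are $O(X^{1/6})$ pairs with $\Delta=0$, and $\mathcal A_d(\alpha)\ll W^{1/2+\varepsilon}$. So (4.1) may be averaged over all pairs at the cost of an error $o(1)$.

**The upper bounds.** Take $d=1$. By (3.3), (3.4), (4.2) and the Cauchy–Schwarz inequality,
$$\langle\mathcal L(\alpha)\rangle\ll\ell^{1/2}\log\ell\qquad(|\alpha|\le1/\ell).$$
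Cauchy's estimate gives $\langle\mathcal L'(0)\rangle\ll\ell^{3/2}\log\ell$. Since $\Lambda_0\ge0$ and $\kappa\ll\ell$, (2.3) yields $\langle\Lambda_j\rangle\ll\ell^{j+1/2}\log\ell$ for $j=0,1$. For a minimal pair of height at most $X$, both the weight and $\Pi(0)$ are $\gg1$. By positivity,
$$\mathcal M_j(X)\ll X^{5/6}\ell^{j+1/2}\log\ell.\tag{4.3}$$

**The average over twists.** We now prove that, for $0\le\Re z\le3/\ell$,
$$\frac1{(1+|z|)\,\#\mathcal D}\Big\langle\Big|\sum_{d\in\mathcal D}Y_d(z)\mathcal B_d(z)\Big|\Big\rangle\ll\ell^{-1/10}.\tag{4.4}$$
Here $m=16|\Delta|/N$ refers to the untwisted pair. The left side is at most $\mathsf{Err}_1+\mathsf{Err}_2+\mathsf{Err}_3$, where we keep respectively the terms with

- $m>\ell^6$;
- $m\le\ell^6$ and $d\mid\Delta$;
- $m\le\ell^6$ and $d\nmid\Delta$.

**Estimation of $\mathsf{Err}_1$ and $\mathsf{Err}_2$.** Use (4.2) and the Cauchy–Schwarz inequality for each $d$. Lemma 2.2 and (3.4) give
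$$\mathsf{Err}_1\ll\ell^{-3/5}\ell^{1/2}=\ell^{-1/10},$$
and (3.5) gives $\mathsf{Err}_2\ll(\ell/D)^{1/2}$.

**Estimation of $\mathsf{Err}_3$.** For each integer $m\le\ell^6$, partition $\mathcal D$ into classes $\mathcal C$ according to the signs $\chi_d(p)$ at the primes with $p\mid m$ or $p\le P$. There are $O(\tau(m))$ classes.

Consider a pair with this value of $m$, and a prime $d\in\mathcal D$ with $d\nmid\Delta$. The twist has conductor $Nd^2$ and root number
$$\omega\chi_d(-N)=\omega\chi_d(m)\chi_d(\Delta),$$
since $\chi_d(-1)=1$ and $mN=16|\Delta|$. Twisting leaves $S$ unchanged and replaces $a_p$ by $\chi_d(p)a_p$ for $p\in S$. Every prime of $S$ divides $m$ or is at most $P$. Hence (2.1) gives
$$Y_d(z)=\chi_d(\Delta)\,d^{2z}\,Y_{\mathcal C}(z)\qquad(d\in\mathcal C,\ d\nmid\Delta),$$
where $Y_{\mathcal C}(z)\ll1+|z|$ depends on the pair and on the class, but not on $d$.

The unknown root number lies in $Y_{\mathcal C}$, which we bound trivially. The factor $\chi_d(\Delta)$ enforces the condition $d\nmid\Delta$. Apply the Cauchy–Schwarz inequality, and then drop by positivity the condition that the pair has the given value of $m$. This gives
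$$\mathsf{Err}_3^2\ll\frac1{(\#\mathcal D)^2}\sum_{m\le\ell^6}\tau(m)\sum_{\mathcal C}\Big\langle\Big|\sum_{d\in\mathcal C}\chi_d(\Delta)d^{2z}\mathcal B_d(z)\Big|^2\Big\rangle.$$
By (3.4) and (3.6), the inner average is $\ll\ell\,\#\mathcal C+\ell(\#\mathcal C)^2/D\ll\ell\,\#\mathcal C$. Therefore
$$\mathsf{Err}_3^2\ll\frac{\ell^7\log\ell}{\#\mathcal D}\ll\frac{(\log\ell)^2}\ell,$$
and (4.4) is proved.

**Contribution of the main term.** Write
$$\langle F\rangle_{\mathcal D}:=\frac1{\#\mathcal D}\sum_{d\in\mathcal D}\big\langle F(d^2a,d^3b)\big\rangle,$$
and fix $P$ so that $C_0P^{-1/2}\le1/200$. By (4.2) and (4.4), the integral in (4.1) has average $O(\ell^{-1/10}\log\ell)$. With (3.3), this gives for large $X$
$$|\langle\mathcal L(\alpha)\rangle_{\mathcal D}-1|\le\frac1{100}\qquad(|\alpha|\le1/\ell).$$
Taking $\alpha=0$, and then using Cauchy's estimate, we get
$$|\langle\Lambda_0\rangle_{\mathcal D}-1|\le\frac1{100},\qquad|\langle\mathcal L'(0)\rangle_{\mathcal D}|\le\frac\ell{100}.\tag{4.5}$$

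To pass to $\Lambda_1$, we discard the twists with $N_d\le X^{1/10}$. The conductors $N$ and $N_d$ agree away from $d$, so for these twists $N\le d^2X^{1/10}$. Then either $|\Delta|\le X^{2/3}$ or $m>X^{1/2}$. The first condition leaves $O(X^{1/3})$ values of $b$ for each $a$, and the second is covered by Lemma 2.2. So for each $d$ these pairs have total weight $O(X^{-1/20})$. The convexity bound gives $\Lambda_0\ll X^{1/40+\varepsilon}$ for their twists. They therefore contribute $o(1)$ to $\langle\Lambda_0\rangle_{\mathcal D}$.

Now (2.3) and (4.5) give
$$\langle\Lambda_1\rangle_{\mathcal D}\ge\Big(\frac1{20}\cdot\frac{99}{100}-\frac1{100}-o(1)\Big)\ell.$$
Thus $\langle\Lambda_j\rangle_{\mathcal D}\gg\ell^j$ for $j=0,1$.

**Conclusion.** Let $T_j(X)$ be the sum of $\Lambda_j$ over all pairs of height at most $X$, minimal or not. The twisted pairs above have height at most $X':=108(2D)^6X$. A given pair with non-zero discriminant arises from $O(\ell/\log D)$ primes $d$, since $d$ divides its discriminant. By positivity,
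$$T_j(X')\gg X^{5/6}\ell^j\,\#\mathcal D\,\frac{\log D}\ell\gg X^{5/6}\ell^{j+7}\gg X'^{\,5/6}\ell^{j-33}.$$
Every large real number is of the form $X'$, and $\log X'\sim\ell$. Hence, for all large $X$,
$$T_j(X)\gg X^{5/6}\ell^{j-33}.\tag{4.6}$$

Each pair with $\Delta\neq0$ is uniquely of the form $(u^4a_0,u^6b_0)$, with $u\ge1$ and $(a_0,b_0)$ minimal. For this pair $\Pi(0)\ll\prod_{p\mid u}(1+p^{-1/2})^2\ll u^{1/4}$. Separating $u\le\ell^4$ from $u>\ell^4$ and using (4.3) in the second range, we obtain
$$T_j(X)\ll\sum_{u\ge1}u^{1/4}\mathcal M_j\Big(\frac X{u^{12}}\Big)\ll\ell^5\mathcal M_j(X)+X^{5/6}\ell^{j+1}\sum_{u>\ell^4}u^{-39/4}.$$
The last term is $O(X^{5/6}\ell^{j-34})$. Comparison with (4.6) gives $\mathcal M_j(X)\gg X^{5/6}\ell^{j-38}$. ∎

We now turn to Tate–Shafarevich groups. For $E$ of analytic rank $j\in\{0,1\}$, put
$$\mathcal S(E):=\frac{L^{(j)}(E,1)\,\big(\#E(\mathbb Q)_{\rm tors}\big)^2}{\Omega_E\operatorname{Tam}(E)},$$
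where $\Omega_E$ is the real period and $\operatorname{Tam}(E)$ is the product of the Tamagawa numbers. The Birch and Swinnerton-Dyer formula is the identity $\mathcal S(E)=\#\text{Ш}(E)\operatorname{Reg}(E)$.

**Corollary 4.2.** *Let $j\in\{0,1\}$.*

1. *The average of $\mathcal S(E)$ over the curves of analytic rank $j$ in $\mathcal E(X)$ is $X^{1/12+o(1)}$.*
2. *For every $\varepsilon>0$, all but a proportion $o(1)$ of these curves satisfy*
$$\mathcal S(E)\le\operatorname{ht}(E)^{1/12}\big(\log\operatorname{ht}(E)\big)^{j+\frac12+\varepsilon}.$$

**Proof of Corollary 4.2.** There are $\asymp X^{5/6}$ such curves, by [BS1] for $j=0$ and [BSk] for $j=1$. Write $h=\operatorname{ht}(E)$. We have $h^{-1/12}\ll\Omega_E\ll h^{-1/12}\log h$ and $\operatorname{Tam}(E)\ll h^\varepsilon$ ([PPVW], §§6.1–6.2), and the torsion is bounded by Mazur's theorem. Hence
$$h^{1/12-\varepsilon}L^{(j)}(E,1)\ll\mathcal S(E)\ll h^{1/12}L^{(j)}(E,1).$$
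By (4.3), the curves with $h\le X\ell^{-48}$ contribute $O(X^{5/6}\ell^{j-39})$ to $\mathcal M_j(X)$. This is negligible against the lower bound of Theorem 4.1, and the first assertion follows. The second follows from (4.3) by Markov's inequality. ∎

**Remark 4.1.** A proof of the Birch and Swinnerton-Dyer formula for every curve of analytic rank at most one is given in the recent preprint [OA]. Nothing above depends on it. Granting that formula, the average of $\#\text{Ш}(E)$ in analytic rank $0$ is $X^{1/12+o(1)}$. It also follows that the bound $\#\text{Ш}(E)\operatorname{Reg}(E)\ll\operatorname{ht}(E)^{1/12+\varepsilon}$, which S. Lang's conjecture ([La]) predicts, holds for almost all curves of analytic rank at most one.

## 5. Analysis of the results

The average of $L(E,1)$ is expected to be bounded above and below by positive constants. We do not prove this stronger statement. The factor $\ell^{1/2}$ in the upper bound comes from taking the absolute value of the short sum. The loss in the lower bound comes mainly from the thinness of the twisted family, and we have not tried to optimize the exponent $38$. Within the twisted family, (4.5) does give the expected order of magnitude for $\Lambda_0$.

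A first moment does not determine typical values. With the convexity bound, Theorem 4.1 shows that $\gg X^{7/12-\varepsilon}$ curves of $\mathcal E(X)$ satisfy $L(E,1)\ge(\log X)^{-39}$. The Lindelöf hypothesis would raise this number to $X^{5/6-\varepsilon}$, with no hypothesis on root numbers.
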